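\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\diam}{\mathrm{diam}}

\begin{document}
\title{Diameters of finite simple groups with four random generators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Babai's diameter conjecture for four random elements of a finite simple group, with no restriction on the rank or the field. For a group $S$ of Lie type, the diameter is $O((\log|S|)^{11/8})$ with high probability, and the exponent tends to $1$ as the number of generators increases.
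\end{abstract}

\maketitle

Let $S$ be a finite group and $X$ a subset of $S$. We write $\diam(S,X)$ for the least $R$ such that every element of $S$ is a product of at most $R$ elements of $X\cup X^{-1}$; it is infinite if $X$ does not generate $S$. When $|X|$ is bounded, counting words shows that the diameter is at least a constant multiple of $\log|S|$. For simple groups, Babai \cite{BS} proposed the following upper bound.

\begin{conj}
\label{Babai}
There is an absolute constant $C$ such that $\diam(S,X)\le(\log|S|)^C$ for every non-abelian finite simple group $S$ and every generating set $X$.
\end{conj}

For groups of Lie type of bounded rank, this is a theorem of Breuillard, Green and Tao \cite{BGT} and of Pyber and Szab\'o \cite{PS}, following Helfgott \cite{H}. For a classical group of dimension $n$ over $\F_q$, there is the general bound $q^{O(n\log^2n)}$ \cite{HMPQ}, and for untwisted groups there are bounds $(\log|S|)^{C(n)}$ with $C(n)$ polynomial in $n$ \cite{BDH}. Much better bounds are known for various classical groups if $X$ contains a transvection \cite{GHS,E}; see \cite{bounded} for elements of bounded support.

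We are concerned with the case that $X$ consists of a bounded number of random elements. Babai and Hayes \cite{BH} settled this case for alternating groups, using two elements. In bounded rank, Breuillard, Green, Guralnick and Tao \cite{BGGT} showed that two random elements give an expander, and hence diameter $O(\log|S|)$, with a constant depending on the rank. In large rank, Eberhard and Jezernik \cite{EJ} proved that $q^{O(1)}$ random elements give diameter at most $q^2n^{O(1)}$. For linear, unitary and symplectic groups, their work combined with \cite{GHS,E} gives diameter $n^{O(\log q)}$ for three random elements. These two bounds have the conjectured form when $q$ is bounded. The following theorem allows both the rank and the field to grow.

\begin{thm}
\label{main}
There is an absolute constant $C$ with the following property. Let $S$ be a finite simple group of Lie type of rank $r$, and let $X$ consist of $k\ge4$ independent, uniformly distributed elements of $S$. Then
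$$\diam(S,X)\le C\,r^{12/2^k}\log|S|$$
with probability tending to $1$ as $|S|\to\infty$, uniformly in $k$.
\end{thm}

As $r^2=O(\log|S|)$, the bound is $O((\log|S|)^{1+6/2^k})$. Together with \cite{BH}, this proves Conjecture~\ref{Babai} for almost all quadruples in all large non-abelian finite simple groups. The theorem also shows that for large $r$, the diameter is $O(\log|S|)$ as soon as $k\ge\log_2\log r$, whatever the field. Our argument needs four elements, and it says nothing about pairs or triples.

Throughout, $G$ denotes one of the groups $\SL_n(q)$, $\SU_n(q)$, $\Sp_n(q)$, $\Omega_n^\epsilon(q)$, where in the last case $q$ is odd if $n$ is odd. We always assume that $n$ exceeds a suitable absolute constant. Logarithms are natural, and implied constants are absolute. \emph{Random} elements of a finite set are uniform and independent, and \emph{with high probability} means with probability $1-o(1)$ as $|G|\to\infty$.

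By \cite{BGGT}, it is enough to prove Theorem~\ref{main} for $S=G/Z(G)$. If $2^k>2\log n$, we can discard generators until $\log n<2^k\le2\log n$, and then $n^{12/2^k}\le e^{12}$. We are therefore reduced to the following statement.

\begin{thm}
\label{classical}
Suppose $16\le2^k\le2\log n$, and let $X$ be the image in $S=G/Z(G)$ of $k$ random elements of $G$. With high probability,
$$\diam(S,X)=O(n^{2+12/2^k}\log q).$$
\end{thm}

We use all but one of the generators to build a large set of short words, any two of which have a quotient with only small eigenspaces. Two generators start the construction, and each further generator enlarges the set, the words already built being treated as coefficients. The last generator has two uses. It lets us reach a rare conjugacy class whose elements have a power, of exponent at most $n$, that differs from the identity by a matrix of small rank. It also lets us conjugate this power to every element of its class.

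Several of the techniques are borrowed. Lemma~\ref{trajectory} uses the trajectory method, which goes back to Broder and Shamir \cite{BrS} and was developed for classical groups in \cite{LaS1,EJ}; we adapt the support estimate of \cite{EJ} to words with coefficients. The role of the coefficients lying between a letter and its inverse is familiar from work on mixed identities, such as \cite{BST}. Proposition~\ref{pingpong} is a version, with several parameters, of ping-pong over a function field for words with coefficients, as in Tomanov \cite{T} and Larsen and Shalev \cite{LaS2}. We combine it with point counting, as in \cite{GHSSV}. The second moment argument in Lemma~\ref{class}, and the plan of taking a power and then conjugating it, follow \cite{BH,EJ}.

Let $V=F^n$ be the natural module of $G$, where $F=\F_{q^2}$ in the unitary case and $F=\F_q$ otherwise. Let $\hat G$ be the full isometry group of $V$, or $\GL(V)$ in the linear case. Then $G$ is the commutator subgroup of $\hat G$, both $[\hat G:G]$ and $|Z(G)|$ are at most $2q$, and $q^{n^2/3}\le|G|\le q^{n^2}$.

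For $g\in\GL(V)$, we define $h(g)$ to be the largest dimension of an eigenspace of $g$ on $V\otimes\bar F$. It is unchanged by conjugation and inversion. If $m_{\lambda,i}$ is the number of Jordan blocks of $g$ with eigenvalue $\lambda$ and size at least $i$, then the centralizer of $g$ in $\End\,V$ has dimension $\sum m_{\lambda,i}^2\le nh(g)$. Thus
\begin{equation}
\label{centralizer}
|C_G(g)|\le q^{2nh(g)}\le|G|^{6h(g)/n}.
\end{equation}

We need three results from the literature. Guralnick, Larsen and Tiep (\cite{GLT1} and \cite[Theorem~1.3]{GLT2}) proved that for every $\epsilon>0$ there exists $\epsilon'>0$ such that, for $n$ large, $|C_G(g)|\le|G|^{\epsilon'}$ implies $|\chi(g)|\le\chi(1)^\epsilon$ for all irreducible characters $\chi$ of $G$. By \eqref{centralizer}, we can fix an absolute constant $\delta\in(0,1/10)$ such that, for $g\in G$,
\begin{equation}
\label{character}
h(g)\le4\delta n\quad\Longrightarrow\quad|\chi(g)|\le\chi(1)^{1/10}\ \text{ for all }\chi.
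\end{equation}
Liebeck and Shalev \cite[Theorem~1.2]{LiS2} proved that for fixed $s>0$ and $n$ large in terms of $s$, the sum $\sum_\chi\chi(1)^{-s}$ tends to $1$ as $|G|\to\infty$. In particular,
\begin{equation}
\label{zeta}
\zeta:=\sum_{\chi\ne1}\chi(1)^{-3/10}=o(1).
\end{equation}
They also proved \cite[Theorem~1.1]{LiS1} that every non-trivial conjugacy class $\mathcal C$ of a non-abelian finite simple group $S$ satisfies
\begin{equation}
\label{cover}
\mathcal C^t=S\quad\text{for some }t=O(\log|S|/\log|\mathcal C|).
\end{equation}

Our first lemma is a standard consequence of Witt's theorem.

\begin{lem}
\label{Witt}
Let $D\subset V$ be a subspace of dimension $s\le n/10$, let $v\in V\setminus D$, and let $z\in\hat G$ be random. Conditionally on $z|_D$, the vector $zv$ is uniformly distributed on a set of at least $|F|^{n-s-3}$ vectors.
\end{lem}

\begin{proof}
Given $z|_D$, the element $z$ is uniform on a coset of the pointwise stabilizer of $D$, so $zv$ is uniform on its set of possible values. In the linear case, this set is $V\setminus zD$.

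In the other cases, let $Q$ be the quadratic form if $G$ is orthogonal, and let $Q(v)=\langle v,v\rangle$ if not. By Witt's theorem, the possible values are the $v'\notin zD$ such that $Q(v')=Q(v)$ and $\langle v',zd\rangle=\langle v,d\rangle$ for all $d\in D$. The last condition defines a coset of $(zD)^\perp$. Now $(zD)^\perp$ contains a non-degenerate subspace of dimension at least $n-2s$, and hence a hyperbolic plane $P$. Our coset is a union of $|F|^{n-s-2}$ cosets of $P$, each of which meets $P^\perp$. Either $Q=0$ or $Q(P)=\F_q$, so each of them contains a solution of $Q(v')=Q(v)$. This leaves at least $|F|^{n-s-2}-|F|^s\ge|F|^{n-s-3}$ possible values.
\end{proof}

Consider a word in one variable with coefficients $c_i\in G$,
\begin{equation}
\label{word}
w(z)=c_\ell z^{\epsilon_\ell}\cdots c_2z^{\epsilon_2}c_1z^{\epsilon_1},\qquad\ell\ge1,\quad\epsilon_i=\pm1.
\end{equation}
We read the indices modulo $\ell$ and call $c_i$ \emph{critical} if $\epsilon_{i+1}=-\epsilon_i$. The next estimate depends on the number of occurrences of $z$, and not on how long the coefficients may be as words in other generators.

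\begin{lem}
\label{trajectory}
Let $\alpha\ge\delta$ and $0<\eta\le1$. Suppose that $\ell\le\delta\eta n/42$ and that $h(c_i)\le\alpha n$ for every critical coefficient of \eqref{word}. Then for random $z\in G$,
$$\Prob\bigl[h(w(z))>(\alpha+\eta)n\bigr]\le q^{-\delta\eta^2n^2/(336\ell)}.$$
\end{lem}

\begin{proof}
We first take $z$ random in $\hat G$ and fix a monic polynomial $f$ over $F$ of degree $d$, where $1\le d\le1/\delta$. Set
$$m=\Bigl\lfloor\frac{\delta\eta n}{42\ell}\Bigr\rfloor\ge\frac{\delta\eta n}{84\ell},\qquad s=m(2d\ell+1)\le\frac{\eta n}{14}.$$
We carry out $m$ trials in succession, revealing values of $z^{\pm1}$ as they are needed. In each trial, we record a new random vector $v_0\in V$, and then, for $i=1,\ldots,d\ell$, the vectors
$$u_i=z^{\epsilon_i}v_{i-1},\qquad v_i=c_iu_i.$$
Let $U_0$ be the span of the vectors recorded in previous trials, and for $i\ge1$, let $U_i$ be the span of all vectors recorded before $u_i$. The trial \emph{fails}, and is stopped at once, if $v_0\in U_0$, or if for some $i\ge1$,
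\begin{equation}
\label{failure}
c_iu_i\in
\begin{cases}
U_i+Fu_i&\text{if $c_i$ is critical,}\\
U_i&\text{otherwise.}
\end{cases}
\end{equation}
At most $s$ vectors are recorded altogether.

As long as the trial has not failed, $v_i$ lies outside the subspace on which $z^{\epsilon_{i+1}}$ has been revealed. This is clear for $i=0$. For $i\ge1$, that subspace is contained in $U_i$ if $\epsilon_{i+1}=\epsilon_i$, and in $U_i+Fu_i$ if $\epsilon_{i+1}=-\epsilon_i$. Lemma~\ref{Witt}, for $z$ or $z^{-1}$, therefore applies at every step. Conditionally on the past, $u_i$ takes each value with probability at most $|F|^{s+3-n}$.

If $c_i$ is critical, \eqref{failure} says that $(c_i-\lambda)u_i\in U_i$ for some $\lambda\in F$. In either case, then, at most $|F|^{\alpha n+s+1}$ values of $u_i$ satisfy \eqref{failure}. It follows that, conditionally on the previous trials, a trial fails with probability at most
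$$(d\ell+1)|F|^{(\alpha-1)n+2s+4}\le|F|^{(\alpha-1)n+7s}\le|F|^{(\alpha+\eta/2-1)n}.$$

If a trial does not fail, then $w(z)^dv_0=v_{d\ell}$ lies outside $U_{d\ell}$, which contains $w(z)^jv_0$ for $0\le j<d$. Thus $f(w(z))v_0\ne0$. The probability that all $m$ initial vectors lie in $\ker f(w(z))$ is therefore at most $|F|^{(\alpha+\eta/2-1)nm}$. These vectors are independent of $z$, so
$$\Prob\bigl[\dim\ker f(w(z))\ge(\alpha+\eta)n\bigr]\le|F|^{-\eta nm/2}.$$

Suppose $w(z)$ has an eigenspace of dimension greater than $(\alpha+\eta)n$. The Galois conjugates of this eigenspace are independent, so the minimal polynomial $f$ of the eigenvalue has degree at most $1/\delta$. There are at most $|F|^{1+1/\delta}$ choices for $f$, and conditioning on $z\in G$ costs a factor of at most $2q\le|F|^2$. As $\eta n\ge42/\delta$, the probability in the lemma is at most
$$|F|^{4/\delta-\eta nm/2}\le|F|^{-\eta nm/4}\le q^{-\delta\eta^2n^2/(336\ell)}.\qedhere$$
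\end{proof}

We call $B\subset G$ \emph{$\alpha$-separated} if $h(bb'^{-1})\le\alpha n$ for all distinct $b,b'\in B$. Our separated sets will have the form
$$(zB)^t=\{zb_1zb_2\cdots zb_t\mid b_1,\ldots,b_t\in B\}.$$
Let $a,a'$ be the products attached to two different sequences $(b_1,\ldots,b_t)$ and $(b'_1,\ldots,b'_t)$, and let $i\le j$ be the first and last places where the sequences differ. If $i=j$, then $aa'^{-1}$ is conjugate to $b_ib_i'^{-1}$. If $i<j$, it is conjugate to
\begin{equation}
\label{quotient}
(zb_{i+1}\cdots zb_j)(zb'_{i+1}\cdots zb'_j)^{-1}b_i'^{-1}b_i.
\end{equation}
Up to a cyclic permutation, this is a word of the form \eqref{word}, with $\ell=2(j-i)<2t$. Its only critical coefficients are $b_jb_j'^{-1}$ and $b_i'^{-1}b_i$.

From now on, $\kappa=\delta/2016$.

\begin{lem}
\label{amplify}
Let $B$ be $\alpha$-separated, where $\delta\le\alpha<\alpha+\eta<1$. Let $t$ be a positive integer such that
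\begin{equation}
\label{range}
t\le\kappa\eta n,\qquad t^2\log|B|\le\kappa\eta^2n^2\log q.
\end{equation}
If $z\in G$ is random, then with probability at least $1-q^{-\eta n}$, the set $(zB)^t$ is $(\alpha+\eta)$-separated and has $|B|^t$ elements.
\end{lem}

\begin{proof}
We apply Lemma~\ref{trajectory} to each of the words \eqref{quotient}. The probability that $h(aa'^{-1})>(\alpha+\eta)n$ for some pair of different sequences is at most
$$|B|^{2t}q^{-3\kappa\eta^2n^2/t}\le q^{-\kappa\eta^2n^2/t}\le q^{-\eta n}.$$
When there is no such pair, the products are distinct, because $h(1)=n$.
\end{proof}

The first inequality in \eqref{range} does not improve as $q$ grows, so for large fields we need another way to begin. We let the variable move in a family depending on about $\delta\sqrt n/2$ parameters and examine the family at infinity.

Set $M=\lfloor\sqrt n\rfloor$ and $\mu=\lfloor\delta M/2\rfloor$. Let $\beta$ be the largest even integer with $M\beta\le n/2-2$, and divide $\{1,\ldots,M\beta\}$ into $M$ intervals of length $\beta$. We define $N_1,\ldots,N_M\in\End\,V$ as follows. In the linear case, we fix a basis $e_1,\ldots,e_n$, and $N_i$ sends $e_{n+1-j}$ to $e_j$ for $j$ in the $i$th interval and kills the other basis vectors. Otherwise, we fix a basis $e_1,\ldots,e_{M\beta}$ of a totally singular subspace, and $N_iv$ is
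$$\sum_j\langle v,e_j\rangle e_j,\qquad\xi\sum_j\langle v,e_j\rangle e_j,\qquad\sum_{j\text{ odd}}\bigl(\langle v,e_j\rangle e_{j+1}-\langle v,e_{j+1}\rangle e_j\bigr)$$
in the symplectic, unitary and orthogonal cases respectively. Here $j$ runs over the $i$th interval, and $\xi^q=-\xi\ne0$. In all cases, $N_iN_{i'}=0$ for all $i,i'$, and for $s_1,\ldots,s_M\in\F_q$, the matrix $1+\sum s_iN_i$ is a product of root elements and so belongs to $G$.

For $I\subset\{1,\ldots,M\}$, let $W_I=\bigoplus_{i\in I}N_iV$ and $K_I=\bigcap_{i\in I}\ker N_i$. Then $W_I\subset K_I$, and $\dim W_I=\dim V/K_I=\beta|I|$. We use the same notation after extending scalars to $\bar F$. If $(s_1,\ldots,s_M)\in\bar F^M$ has support $I$, then $\sum s_iN_i$ has image $W_I$ and kernel $K_I$. We call $g\in G$ \emph{transverse} if
\begin{equation}
\label{transverse}
V=gW_I\oplus K_I\quad\text{for all }I.
\end{equation}

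\begin{lem}
\label{Bruhat}
If $q\ge2n$, a random element of $G$ is transverse with probability at least $1-2^{M+1}n/q$.
\end{lem}

\begin{proof}
Fix $I$, and choose a Borel subgroup $\mathcal B$ of $G$ stabilizing $W_I$ and $K_I$. As $\dim W_I\le n/2-2$, the longest element $\sigma_0$ of the Weyl group carries $W_I$ to a complement of $K_I$, and so does every element of $\mathcal B\sigma_0\mathcal B$. At most $n^j$ elements of the Weyl group have length $j$ less than that of $\sigma_0$, and the Bruhat cell of each has at most $q^{-j}|\mathcal B\sigma_0\mathcal B|$ elements. The complement of the big cell therefore has density at most $\sum_{j\ge1}(n/q)^j\le2n/q$. Now sum over $I$.
\end{proof}

Assume $q\ge M$, and fix distinct $\theta_1,\ldots,\theta_M\in\F_q$. For a polynomial $\phi$ of degree less than $\mu$, we put
$$N_\phi=\sum_{i=1}^M\phi(\theta_i)N_i,\qquad u_\phi=1+N_\phi.$$
Thus $u_\phi^{-1}=1-N_\phi$, and $u_\phi\in G$ if $\phi$ has coefficients in $\F_q$.

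\begin{prop}
\label{pingpong}
Let $\ell\ge1$, let $\epsilon_1,\ldots,\epsilon_\ell\in\{\pm1\}$, and suppose that $d_1^{\pm1},\ldots,d_\ell^{\pm1}\in G$ are all transverse. Set
$$w_\phi=u_\phi^{\epsilon_1}d_1u_\phi^{\epsilon_2}d_2\cdots u_\phi^{\epsilon_\ell}d_\ell.$$
If $\phi$ is a random polynomial over $\F_q$ of degree less than $\mu$, then
$$\Prob\bigl[h(w_\phi)>\delta n\bigr]\le q^{4/\delta}(n\ell/q)^\mu.$$
\end{prop}

\begin{proof}
Fix $\lambda\in\bar F^\times$. The entries of
$$\Phi(\phi)=w_\phi-2\lambda+\lambda^2w_\phi^{-1}=(w_\phi-\lambda)^2w_\phi^{-1}$$
are polynomials of degree at most $\ell$ in the $\mu$ coefficients of $\phi$. The homogeneous part of degree $\ell$ is $\pm T_+\pm\lambda^2T_-$, where
$$T_+=N_\phi d_1N_\phi d_2\cdots N_\phi d_\ell,\qquad T_-=d_\ell^{-1}N_\phi\cdots d_2^{-1}N_\phi d_1^{-1}N_\phi.$$

We claim that this part has rank at least $(1-\delta)n$ at every non-zero $\phi$ over $\bar F$. Let $I=\{i\mid\phi(\theta_i)\ne0\}$, so $|I|>M-\mu$. By \eqref{transverse}, each $N_\phi d_i^{\pm1}$ maps $W_I$ bijectively to itself. Hence $T_+$ has image $W_I$ and kernel $d_\ell^{-1}K_I$, while $T_-$ has image $d_\ell^{-1}W_I$ and kernel $K_I$. Since $W_I\subset K_I$ and $V=d_\ell^{-1}W_I\oplus K_I$, the two images meet in $0$, and the two kernels span $V$. The rank of $\pm T_+\pm\lambda^2T_-$ is therefore
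$$2\beta|I|\ge(1-\delta/2)\,2\beta M\ge(1-\delta/2)(n-4-4M)\ge(1-\delta)n,$$
as claimed.

Let $e=\lceil(1-\delta)n\rceil$. If the $\lambda$-eigenspace of $w_\phi$ has dimension greater than $\delta n$, then all $e\times e$ minors of $\Phi(\phi)$ vanish. Homogenize these minors in degree $e\ell$. By the claim, their common zero set in projective $\mu$-space misses the hyperplane at infinity, so it is finite. By B\'ezout's inequality, it has at most $(n\ell)^\mu$ points.

Finally, if $\phi$ is defined over $\F_q$, an eigenvalue of $w_\phi$ with an eigenspace of dimension greater than $\delta n$ has degree at most $1/\delta$ over $F$. So we need consider at most $|F|^{1+1/\delta}\le q^{4/\delta}$ values of $\lambda$.
\end{proof}

\begin{prop}
\label{start}
Let $L=\lfloor\kappa\delta\sqrt n\log q\rfloor$, and let $x,y\in G$ be random. With high probability, $(x\{1,y\})^L$ is $3\delta$-separated and has $2^L$ elements.
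\end{prop}

\begin{proof}
By Lemma~\ref{trajectory}, applied to $w(z)=z$ with $\alpha=\eta=\delta$, we have $h(y)\le2\delta n$ with high probability. Then $B=\{1,y\}$ is a $2\delta$-separated set with two elements. If $\log q\le\sqrt n$, then $L\le\kappa\delta n$, so \eqref{range} holds for $t=L$ and $\eta=\delta$, and Lemma~\ref{amplify} gives the result.

Suppose $\log q>\sqrt n$. Each of the eight elements
\begin{equation}
\label{eight}
x^{\pm1},\quad(yx)^{\pm1},\quad y^{\pm1},\quad x^{-1}y^{\pm1}x
\end{equation}
is uniformly distributed. By Lemma~\ref{Bruhat}, all are transverse, except with probability at most
$$2^{M+4}n/q\le16(\log q)^2q^{\log2-1}=o(1).$$
Let $\phi$ be random as in Proposition~\ref{pingpong}, independently of $x$ and $y$. The pair $(xu_\phi,y)$ is uniform on $G^2$, so it is enough to prove the assertion for $(xu_\phi B)^L$. If we substitute $z=xu_\phi$ in \eqref{quotient} and move the initial $x$ to the end, we obtain a word $w_\phi$ with $\ell<2L$ and with every $d_i$ in the list \eqref{eight}. Given that these elements are transverse, the probability that $h(w_\phi)>\delta n$ for one of these words is at most
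$$4^Lq^{4/\delta}(2nL/q)^\mu.$$
Here $4^L\le q^{\delta\sqrt n/12}$, $2nL\le2(\log q)^4\le\sqrt q$, and $\mu\ge\delta\sqrt n/3$. So the probability is at most $q^{4/\delta-\delta\sqrt n/12}\le1/q$. The remaining quotients, which come from sequences differing in just one place, are conjugate to $y^{\pm1}$.
\end{proof}

We can now construct the two separated sets that we need.

\begin{prop}
\label{growth}
Suppose $16\le2^k\le2\log n$, and take $k-1$ random elements of $G$. With high probability, there exist $4\delta$-separated sets $A,A'\subset G$ such that:
\begin{enumerate}
\item[1.] $\log|A|\ge c\,n^{2-12/2^k}\log q$, where $c>0$ is absolute, and the elements of $A$ are words of length at most $4\log|A|$ in the given elements.
\item[2.] $|A'|\ge q^{27n}$, and the elements of $A'$ are words of length $O(n\log q)$ in the given elements.
\end{enumerate}
\end{prop}

\begin{proof}
Call the elements $x,y,z_1,\ldots,z_J$, where $J=k-3\ge1$. Let $A_0$ be the set in Proposition~\ref{start}, and put
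$$\Lambda=n^2\log q,\qquad\eta_j=2^{j-J-1}\delta\quad(1\le j\le J).$$
We define $A_j$ recursively, writing $H_j=\log|A_j|$. Let
$$t_j=\Bigl\lfloor\eta_j\sqrt{\kappa\Lambda/H_{j-1}}\Bigr\rfloor.$$
If $t_j\ge2$, we set $A_j=(z_jA_{j-1})^{t_j}$, and otherwise we set $A_j=A_{j-1}$.

The second inequality in \eqref{range} holds by the choice of $t_j$. The first holds because
\begin{equation}
\label{initial}
H_{j-1}\ge H_0=L\log2\ge\tfrac12\kappa\delta n^{-3/2}\Lambda.
\end{equation}
Moreover, $z_j$ is independent of $A_{j-1}$, and $\eta_j\ge\delta/\log n$, so $\sum_jq^{-\eta_jn}=o(1)$. With high probability, then, the conclusion of Lemma~\ref{amplify} holds at every step with $t_j\ge2$. As $\sum_j\eta_j<\delta$, the set $A=A_J$ is $4\delta$-separated.

We have $H_j=t_jH_{j-1}$ if $t_j\ge2$, and $H_j=H_{j-1}$ if not. In both cases,
$$H_j/\Lambda\ge\tfrac12\sqrt\kappa\,\eta_j\,(H_{j-1}/\Lambda)^{1/2}.$$
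Iterating and using \eqref{initial}, we obtain
$$H_J/\Lambda\ge(H_0/\Lambda)^{2^{-J}}\prod_{i=0}^\infty\bigl(2^{-i-2}\delta\sqrt\kappa\bigr)^{2^{-i}}\ge c\,n^{-12/2^k}.$$
The elements of $A_j$ have length at most $R_j$, where $R_0=2L$, and $R_j$ is $t_j(R_{j-1}+1)$ or $R_{j-1}$ according as $t_j\ge2$ or not. A step with $t_j\ge2$ increases the ratio $R_j/H_j$ by $1/H_{j-1}$ and at least doubles $H_j$. Hence $R_J/H_J\le2/\log2+2/H_0\le4$.

For $A'$, we take $(z_1A_0)^t$ with $t=\lceil27n\log q/H_0\rceil$. Since $t=O(\sqrt n)$ and $H_0=O(\sqrt n\log q)$, condition \eqref{range} holds with $\eta=\delta$, and Lemma~\ref{amplify} applies. The words have length at most $t(2L+1)=O(n\log q)$.
\end{proof}

The next two lemmas describe the effect of the last generator.

\begin{lem}
\label{transitive}
Let $A\subset G$ be non-empty and $4\delta$-separated, and let $z\in G$ be random. With high probability, uniformly in $A$, we have $(AzA)^{12}\omega=\Omega$ for every transitive $G$-set $\Omega$ with $|\Omega|\le|A|$ and every $\omega\in\Omega$.
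\end{lem}

\begin{proof}
Let $\rho$ be a non-trivial irreducible unitary representation with character $\chi$, where $\chi(1)\le|A|$. Let $T=|A|^{-1}\sum_{a\in A}\rho(a)$. By \eqref{character}, the Hilbert--Schmidt norm of $T$ satisfies
$$\|T\|^2=|A|^{-2}\sum_{a,a'\in A}\chi(aa'^{-1})\le\frac{\chi(1)}{|A|}+\chi(1)^{1/10}\le2\chi(1)^{1/10}.$$
By Schur's lemma,
$$\E\,\|T\rho(z)T\|^2=\|T\|^4/\chi(1)\le4\chi(1)^{-4/5}.$$
By Markov's inequality, with probability at least $1-4\zeta$ we have $\|T\rho(z)T\|\le\chi(1)^{-1/4}$ for all such $\rho$ at once.

Fix $z$ with this property, and let $\Theta$ be the average of the operators $aza'$ on $\ell^2(\Omega)$, for $a,a'\in A$. Every constituent $\chi$ of $\ell^2(\Omega)$ has degree at most $|A|$ and multiplicity at most $\chi(1)$. By transitivity, the $\chi$-isotypic components of the point masses $1_\omega$ all have the same norm, whose square is therefore at most $\chi(1)^2/|\Omega|$. So for all $\omega,\omega'\in\Omega$,
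$$\Bigl|\langle\Theta^{12}1_\omega,1_{\omega'}\rangle-\frac1{|\Omega|}\Bigr|\le\frac1{|\Omega|}\sum_{\chi\ne1}\chi(1)^2\chi(1)^{-3}\le\frac{\zeta}{|\Omega|}.$$
By \eqref{zeta}, the inner product is positive, which means that $\omega'\in(AzA)^{12}\omega$.
\end{proof}

\begin{lem}
\label{class}
Let $A'\subset G$ be $4\delta$-separated with $|A'|\ge q^{27n}$, let $g\in G$ satisfy $h(g)\le13$, and let $z\in G$ be random. With high probability, uniformly in $A'$ and $g$, the set $zA'$ contains a conjugate of $g$.
\end{lem}

\begin{proof}
Let $Y$ be the number of $a\in A'$ with $za\in g^G$, and let $p=1/|C_G(g)|$. By \eqref{centralizer}, $\E\,Y=p|A'|\ge q^n$. For distinct $a,a'\in A'$, the Frobenius formula and \eqref{character} give
$$\Prob\bigl[za\in g^G,\ za'\in g^G\bigr]=p^2\sum_\chi\frac{|\chi(g)|^2\chi(a^{-1}a')}{\chi(1)}\le p^2(1+\zeta).$$
Chebyshev's inequality now gives $\Prob[Y=0]\le q^{-n}+\zeta$.
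\end{proof}

It remains to choose the conjugacy class. We use permutation matrices, whose orders do not depend on $q$.

\begin{lem}
\label{target}
Let $m$ be a power of $3$ with $3\le m\le n/20$. There exist $g\in G$ and a positive integer $\nu\le n$ such that $h(g)\le13$, the class of $g^\nu$ in $G$ has at most $q^{8mn}$ elements, and its image in $S=G/Z(G)$ has at least $q^{mn/3}$ elements.
\end{lem}

\begin{proof}
Let $n'=n$ in the linear case and $n'=\lfloor n/2\rfloor-1$ otherwise. The alternating group of degree $n'$ embeds in $\hat G$. In the linear case it permutes a basis, and otherwise it permutes $n'$ mutually orthogonal hyperbolic pairs and acts trivially on their orthogonal complement. Being perfect, it lies in $G$.

Let $\nu$ be the largest integer prime to $6$ with $\nu\le n'-m$, so $n'-m-\nu\le3$. Let $g$ be the product of two disjoint cycles, of lengths $\nu$ and $m$. Both lengths are odd, so $g\in G$. As an $F[g]$-module, $V$ is the direct sum of at most $4$ cyclic modules and a trivial module of dimension at most $9$. Thus $h(g)\le13$.

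The element $\tau=g^\nu$ is an $m$-cycle, so $D=(\tau-1)V$ has dimension $s\in\{m-1,2(m-1)\}$. There are at most $|F|^{2sn}\le q^{8mn}$ matrices of rank $s$, which gives the upper bound. By Lemma~\ref{Witt}, the $\hat G$-orbit of an ordered basis of $D$ has at least $|F|^{s(n-s-3)}$ elements. Hence the $\hat G$-orbit of $D$, and so also that of $\tau$, has at least $|F|^{s(n-2s-3)}$ elements. Dividing by $[\hat G:G]\,|Z(G)|\le4q^2$, and using $2\le s\le n/10$, we see that the class in $S$ has at least $q^{sn/2}\ge q^{mn/3}$ elements.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{classical}]
We condition on the first $k-1$ generators and take $A$ and $A'$ as in Proposition~\ref{growth}. Let $m$ be the largest power of $3$ such that $q^{20mn}\le|A|$. As $|A|\le q^{n^2}$, we have $m\le n/20$, while
$$m\ge\frac{c}{60}\,n^{1-12/2^k}\ge\frac c{60}\,n^{1/4}\ge3.$$
Choose $g$ and $\nu$ as in Lemma~\ref{target}. The last generator $z$ is independent of these choices, so with high probability the conclusions of Lemmas \ref{transitive} and \ref{class} both hold.

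Choose $a\in A'$ with $za$ conjugate to $g$. Then $\tau=(za)^\nu$ is a word of length $O(n^2\log q)$ in the generators. Its conjugacy class has at most $|A|$ elements, so each of them is obtained by conjugating $\tau$ by an element of $(AzA)^{12}$. Thus every element of $\tau^G$ has length $O(n^2\log q)$. The image $\mathcal C$ of this class in $S$ has at least $q^{mn/3}$ elements, so by \eqref{cover}, $\mathcal C^t=S$ for some $t=O(n/m)=O(n^{12/2^k})$. It follows that $\diam(S,X)=O(n^{2+12/2^k}\log q)$.
\end{proof}

\end{document}
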